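# Linear programming with logarithmically many factorizations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The classical interior point bound charges $O(\sqrt n)$ matrix factorizations for each halving of the duality gap. We show that one factorization suffices, and that it never has to be updated. The rest of a halving can be done with $O(\sqrt n)$ back-solves, which is optimal for black-box access to that factorization. Given the explicit inverse, it can instead be done with $O(n^2\log^2 n)$ operations. Both results extend to convex quadratic programs and monotone linear complementarity problems. It follows that linear programs can be solved to high accuracy in $\tilde O(n^\omega)$ operations for every value of the matrix multiplication exponent, in $\tilde O(n\tau^{\omega-1})$ operations for treewidth $\tau$, and in $\tilde O(n^2)$ operations when there are $O(n)$ nonzeros.

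## 1. Introduction

Consider the linear program
$$\min\{c^Tx: Ax=b,\ x\ge0\},\qquad A\in\mathbb R^{d\times n},\quad d\le n. \tag{LP}$$
We count exact real operations, including comparisons, square roots and exponentials. Throughout, $\omega\ge2$ is any exponent for which $n\times n$ matrices can be multiplied in $O(n^\omega)$ operations, and $\tilde O$ hides powers of $\log n$. Unmarked norms are Euclidean.

### 1.1 Previous results

**Reusing factorizations.** Short-step methods halve the duality gap with $O(\sqrt n)$ Newton systems [1], and Lee and Sidford need $\tilde O(\sqrt d)$ [2]. The matrix changes from one iteration to the next.

A factorization usually costs far more than a back-solve. Gondzio and Sobral [3] therefore analyzed a method that alternates Newton steps with Broyden steps that reuse the last factorization. Depending on the setting, they obtained $O(n)$, $O(n^3)$ or $O(n^5)$ iterations per halving, half of which are factorizations. They asked about many cheap steps per factorization, about lower degrees, and about quadratic programs.

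Partial updating [4, 5] replaces refactorization by $O(n)$ rank-one updates per halving, on average. Vladu's quasi-Newton method [6] uses $\tilde O(\sqrt{nd})$ steps and rank-one updates. For $d=\Theta(n)$, these methods avoid factorizations at the price of about $n$ solves instead of $\sqrt n$.

**Running time.** Cohen, Lee and Song [7] solved (LP) in about $n^\omega+n^{2.5-\alpha/2}+n^{2+1/6}$ operations, where $\alpha$ is the dual exponent of matrix multiplication. Van den Brand [8] derandomized this, and Jiang, Song, Weinstein and Zhang [9] improved $1/6$ to $1/18$. These results left open whether linear programming is as fast as matrix multiplication for every value of $\omega$. Bounds for structured programs appear in the table below.

### 1.2 New results

Let $\mathcal M\subset\mathbb R^n\times\mathbb R^n$ be an $n$-dimensional affine space whose directions $(\Delta x,\Delta s)$ satisfy $\Delta x^T\Delta s\ge0$. We consider two cases.

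- **Linear and convex quadratic programs.** Here $\mathcal M=\{(x,s):Ax=b,\ s=c+Qx-A^Ty\text{ for some }y\}$, with $Q\succeq0$ and $A$ of full row rank. The duality gap is $x^Ts$.
- **Monotone linear complementarity problems.** Here $\mathcal M=\{(x,s):s=Mx+q\}$, with $M+M^T\succeq0$.

Put $\mu=x^Ts/n$. We use the wide neighborhood
$$\mathcal N=\{(x,s)\in\mathcal M: x,s>0,\ x_is_i\ge\mu/4\ \text{ for all } i\}.$$
For $0<\sigma\le1/2$, a **$\sigma$-phase** takes a point of $\mathcal N$ and returns a point of $\mathcal N$ whose gap is at most $\sigma$ times as large.

A **back-solve** finds, for a given $g$, the direction of $\mathcal M$ with $S\Delta x+X\Delta s=g$. The matrices $X=\operatorname{diag}(x)$ and $S=\operatorname{diag}(s)$ are always those of the point where the phase starts. One factorization of the Newton matrix thus serves the whole phase.

**Theorem 1.** A $\sigma$-phase can be performed deterministically with one inversion of the Newton matrix and $O(\sigma^{-1}n^2\log^2n)$ further operations.

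**Theorem 2.** A $\sigma$-phase can be performed deterministically with at most $45\sqrt{n/\sigma}$ back-solves and $O((n/\sigma)^{3/2})$ further operations.

So $O(\log(1/\varepsilon))$ factorizations and $O(\sqrt n\log(1/\varepsilon))$ back-solves reduce the gap by a factor $\varepsilon$. This keeps the classical number of solves and divides the number of factorizations by $\sqrt n$. The number of back-solves per phase is optimal up to a constant.

**Theorem 3.** Let $n\ge8$ be even and $1/n\le\sigma\le1/2$. There is a distribution of linear programs with $AA^T=I$, $b=A\mathbf1$ and $c=\mathbf1$ that has the following property. Suppose a randomized algorithm accesses $A$ only through at most $\frac1{160}\sqrt{n/\sigma}-4$ products of $A$ or $A^T$ with vectors. Then with probability at least $1/2$ it fails to output a feasible primal-dual pair with gap at most $\sigma n$.

In these programs $x=s=\mathbf1$ is exactly central, and a back-solve there costs two products.

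To state running times, suppose (LP) has an optimal solution with $\|x^*\|_1\le\rho$, where $\rho$ is known. Let $\|A\|_1$ be the largest $\ell_1$-norm of a column. For $0<\delta\le1/2$, a **$\delta$-solution** is an $x\ge0$ with
$$c^Tx\le\mathrm{OPT}+\delta\rho\|c\|_\infty,\qquad \|Ax-b\|_1\le\delta(\rho\|A\|_1+\|b\|_1).$$
This is the kind of guarantee given in [7–9].

Take a binary tree of depth $O(\log n)$ whose leaves are the columns of $A$. Assign each row to the lowest node whose leaves contain the support of that row. The tree is a **dissection of width $\tau$** if no node receives more than $\tau$ rows. Every matrix has a dissection of width $d$. A tree decomposition with bags of size at most $\tau$ gives one of width $\tau$ (Section 4).

**Theorem 4.** A $\delta$-solution can be computed:

- **(a)** deterministically in $O((n^\omega+n^2\log^2n)\log(n/\delta))$ operations, and for fixed $\omega>2$ in $O\big(n^\omega(1+\log(1/\delta)/\log n)\big)$ operations;
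- **(b)** in $\tilde O(n\tau^{\omega-1}\log(1/\delta))$ expected operations, given a dissection of width $\tau$;
- **(c)** in $\tilde O((d+\sqrt n)N\log(1/\delta))$ expected operations, where $N=n+\operatorname{nnz}(A)$, without fast matrix multiplication.

The second bound in (a) uses only a constant number of matrix inversions when $\delta=n^{-O(1)}$. The table compares Theorem 4 with the best bounds known to us, omitting logarithmic and $n^{o(1)}$ factors.

| Class | Previous | This paper |
|---|---|---|
| General | $n^\omega+n^{2.5-\alpha/2}+n^{2+1/18}$ [9] | $n^\omega$ |
| $d$ rows | the general bound, or $nd+d^{2.5}$ [10] | $nd^{\omega-1}$ |
| Treewidth $\tau$ | $n\tau^2$ [11], $n\tau^{(\omega+1)/2}$ [12] | $n\tau^{\omega-1}$ |
| $N$ nonzeros | the bounds above, or $\sqrt d\,(N+d^2)$ [13] | $(d+\sqrt n)N$ |

Recent work allows $\omega$ arbitrarily close to $9/4$ [14] and gives $\alpha\ge1/2$ [15]. With these values:

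- The exponent of the treewidth falls from $13/8$ to $5/4$.
- For $N=O(n)$ and $d=\Theta(n)$, the exponent of $n$ falls from $9/4$ to $2$. This matches the exact-arithmetic bound of conjugate gradients for a single linear system.
- The bound for $d$ rows improves on both listed bounds when $n=d^\gamma$ with $1<\gamma<5/4$.
- The exponent for dense square programs remains $9/4$, but any future improvement of $\omega$ now carries over.

**Scope.** We do not analyze rounding errors. In particular, (c) uses exact Krylov computations and is not a bit-complexity bound, unlike Kelner's recent result for linear systems [16]. Our cheap steps are not Broyden steps, so we make no claim about the specific algorithm of [3]. Theorem 3 does not cover algorithms that refactorize or read the entries of $A$.

**Ideas and their sources.** We do not follow the central path within a phase. We freeze the scaling and average points of $\mathcal M$ that may violate the sign constraints. A coordinate can build up a large violation only by lowering the gap of the average. That gap stays positive, so few coordinates do this, and only those need frequent updates.

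The underlying iteration is Douglas–Rachford splitting [17] for a barrier problem, as in ADMM-based interior point methods [18]. Alternating a fixed-projection procedure with rescaling is the pattern of Chubanov's method [19]. Hyperbolic-cosine potentials and lazy updates appear in [7], and the sketching scheme of Section 4 is adapted from [11]. The conditioning argument of Section 6 is in the style of [20].

## 2. The averaging lemma

Let the phase start at $(x,s)\in\mathcal N$ and put $D=(XS^{-1})^{1/2}$. Apply the map $(x',s')\mapsto(D^{-1}x',Ds')/\sqrt\mu$ to $\mathcal M$. It divides every product $x_i's_i'$ by $\mu$, so it preserves both the neighborhood and the inequality $\Delta x^T\Delta s\ge 0$. The starting point becomes $(v,v)$, where
$$\|v\|^2=n,\qquad v_i\ge1/2.$$
We must find a point of $\mathcal N$ with gap at most $\sigma n$.

Write points as $(p+u,\,p-u)$. Directions of $\mathcal M$ satisfy $\|\Delta u\|\le\|\Delta p\|$. Since $\dim\mathcal M=n$, there is a matrix $C$ with $\|C\|\le1$ such that
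$$\mathcal M=\{(p+u,\,p-u):\ p\in\mathbb R^n,\ u=C(p-v)\}.$$
The scaled Newton system prescribes $\Delta p$ and returns $\Delta u$. Hence a product with $C$ costs one back-solve, and $C$ can be read off the inverse Newton matrix in $O(n^2)$ operations. For a linear program, $C=I-2P$, where $P$ is the orthogonal projector onto the range of $DA^T$.

The gap at the point with parameter $p$ is
$$G(p)=\|p\|^2-\|C(p-v)\|^2 .$$
This function is convex because $\|C\|\le1$, and $G(v)=n$.

Put $\theta=\sigma/2$ and $\varphi(a)=\sqrt{a^2+\theta}$. Scalar functions and inequalities act on vectors coordinatewise. A **run** is a finite nonempty list of triples $(\lambda_k,p^k,a^k)$ with $\lambda_k>0$ and $p^k\ge\varphi(a^k)$. With $u^k=C(p^k-v)$, define
$$t=\sum_k\lambda_k,\qquad Z=\sum_k\lambda_k(u^k-a^k),\qquad E=\sum_k\lambda_k\big(n\theta-G(p^k)\big).$$
Given $W>0$, the **output** of the run is the point $(\bar x,\bar s)\in\mathcal M$ with parameter
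$$\bar p=\frac{Wv+\sum_k\lambda_kp^k}{W+t}.$$

**Lemma 5.** Suppose $\|Z\|_\infty\le W/2$.

- **(a)** Then $E\le n(W+\theta t)$.
- **(b)** If also $E\ge0$ and $t\ge W/\theta$, the output lies in $\mathcal N$ and has gap at most $\sigma n$.

*Proof.* Since $Wv\pm Z\ge0$,
$$(W+t)\bar x=Wv+Z+\sum_k\lambda_k(p^k+a^k)\ \ge\ \sum_k\lambda_k(p^k+a^k)>0,$$
$$(W+t)\bar s=Wv-Z+\sum_k\lambda_k(p^k-a^k)\ \ge\ \sum_k\lambda_k(p^k-a^k)>0.$$
We have $(p_i^k+a_i^k)(p_i^k-a_i^k)\ge\theta$, so Cauchy–Schwarz gives
$$\bar x_i\bar s_i\ge\frac{\theta t^2}{(W+t)^2}. \tag{1}$$
By convexity of $G$,
$$0<(W+t)\,\bar x^T\bar s\le Wn+\sum_k\lambda_kG(p^k)=n(W+\theta t)-E. \tag{2}$$
This proves (a).

Under the hypotheses of (b), inequality (2) gives $\bar\mu:=\bar x^T\bar s/n\le2\theta t/(W+t)\le\sigma$. With (1) and $t\ge W$, we get $\bar x_i\bar s_i/\bar\mu\ge t/(2(W+t))\ge1/4$. ∎

## 3. A phase with nearly linearly many coordinate updates

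Set $W=4\ln(8n)$ and $T=W/\theta$. Divide the time interval $[0,T]$ into $2^L$ steps of length $h$, where $L$ is the least integer for which $h\le1/(48nW)$. There are $O(\sigma^{-1}n\log^2n)$ steps.

The algorithm keeps a vector $z$ and a lazy copy $\hat z$, both initially zero. A step does the following.

1. Let $a=\sinh\hat z$, $p=\varphi(a)$ and $u=C(p-v)$. Append $(h,p,a)$ to the run.
2. Set $z\leftarrow z+h(u-a)$.
3. *Refresh* some coordinates $i$ by setting $\hat z_i\leftarrow z_i$.

Thus $z$ is always the vector $Z$ of the current run. The *age* of a coordinate is the time since its last refresh, or since time $0$ if there has been none. A refresh rule is **admissible** if, after every step and for all $i$,
$$|z_i-\hat z_i|\le\tfrac12,\qquad \mathrm{age}_i\cdot\cosh\hat z_i\le\tfrac1{12}. \tag{3}$$
We enforce the second condition by refreshing $i$ whenever it fails, and call this a *timer refresh*. We regard $a,p,u,\hat z$ as step functions of time.

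**Lemma 6.** For every admissible rule, the output at time $T$ completes a $\sigma$-phase. There are at most $48nWT$ timer refreshes, and
$$\int_0^T\|u-a\|^2\,dt\le4nW. \tag{4}$$

*Proof.* Let $\Phi=\sum_i\cosh z_i$ and $\Psi=\int_0^t\|u-a\|^2$. We show by induction that $\Phi\le2nW$ after every step. Initially $\Phi=n$.

Suppose the bound has held up to the start of the current step. By (3),
$$\sum_i\cosh\hat z_i\le e^{1/2}\Phi\le4nW. \tag{5}$$
Since $|a_i|\le p_i\le\cosh\hat z_i$, we have $\|u-a\|\le\|p\|+\|v\|+\|a\|\le9nW$. So the step changes each $z_i$ by at most $1/2$. By (5), it increases $\mathrm{age}_i\cosh\hat z_i$ by at most $1/12$.

After the step, $|z_i|\le\ln(4nW)+1/2\le W/2$, where the last inequality follows from $W\le9n$. Lemma 5(a) therefore gives
$$E\le2nW. \tag{6}$$

We now bound $E$ from below. Because $p=\varphi(a)$,
$$E=\int_0^t\big(\|u\|^2-\|a\|^2\big)=\int_0^t2a^T(u-a)+\Psi.$$
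Split the history of coordinate $i$ into *epochs* at its refreshes, including the unfinished last epoch. Consider an epoch of length $\ell$ in which $z_i$ goes from $\hat z_i$ to $\hat z_i+y$. Let $\psi$ be the integral of $(u_i-a_i)^2$ over this epoch. By (3) and the one-step bounds, $|y|\le1$ and $\ell\cosh\hat z_i\le1/6$. By Cauchy–Schwarz, $y^2\le\ell\psi$. Hence
$$y^2\cosh\hat z_i\le\psi/6. \tag{7}$$
Throughout the epoch $a_i=\sinh\hat z_i$, so Taylor's theorem gives
$$2\cosh(\hat z_i+y)-2\cosh\hat z_i\le2a_iy+e\,y^2\cosh\hat z_i\le2a_iy+\psi/2.$$
Summing over all epochs and coordinates yields
$$E\ge2(\Phi-n)+\Psi/2\ge0. \tag{8}$$

Together, (6) and (8) give $\Phi\le n+nW\le2nW$, which closes the induction. They also give (4), and Lemma 5(b) applies at time $T$.

An epoch that ends in a timer refresh contributes more than $1/12$ to $\int_0^T\sum_i\cosh\hat z_i$. By (5) this integral is at most $4nWT$, so there are at most $48nWT$ such epochs. ∎

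**Proof of Theorem 1.** Compute $C$, and refresh a coordinate exactly when (3) fails for it. An epoch that ends with $|y|>1/2$ has $\psi>3/2$ by (7). By (4) there are at most $3nW$ such epochs. So there are $O(\sigma^{-1}n\log^2n)$ steps and refreshes in total.

A refresh changes one entry of $p$, and we update $u$ by adding a multiple of one column of $C$. Each refresh and each step therefore costs $O(n)$ operations. ∎

## 4. Linear programs of small width

We first relate dissections to treewidth. As in [11, 12], consider the graph on the rows of $A$ in which two rows are adjacent if they share a column. Suppose it has a given tree decomposition with bags of size at most $\tau$. The support of each column is a clique, so we can attach the column to a bag containing its support.

Given a set $\nu$ of at least two columns, choose a centroid bag for $\nu$. Each component left by deleting that bag carries at most half of $\nu$. Treat each column attached to the centroid as a separate part, and group all parts into two sets of size at most $2|\nu|/3$. Any row that meets both sets belongs to the centroid bag. Recursing gives a dissection of width $\tau$. This standard centroid construction takes nearly linear time and is done once.

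**Proposition 7.** For a linear program with full row rank and a given dissection of width $\tau$, a $\frac12$-phase takes $\tilde O(n\tau^{\omega-1})$ expected operations.

*Proof.* We run the algorithm of Section 3 without storing $u$ or $z$. Identify each node of the dissection with its set of leaves.

**Step 1: represent the projector.** Let $B_\nu$ consist of the columns of $DA^T$ that correspond to rows assigned to $\nu$. Working up from the leaves, compute
$$V_\nu=B_\nu-\sum_{\nu'\subsetneq\nu}U_{\nu'}(V_{\nu'}^TB_\nu),\qquad U_\nu=V_\nu(V_\nu^TV_\nu)^{-1}.$$
These matrices vanish outside the coordinates in $\nu$. By full row rank, they have at most $\min(\tau,|\nu|)$ columns.

This is block Gram–Schmidt. Siblings have disjoint supports, so by induction $\sum_{\nu'\subseteq\nu}U_{\nu'}V_{\nu'}^T$ is the orthogonal projector onto the span of all $B_{\nu'}$ with $\nu'\subseteq\nu$. In particular,
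$$P=\sum_\nu U_\nu V_\nu^T.$$
Each pair $\nu'\subseteq\nu$ costs $O(|\nu'|\tau^{\omega-1})$ operations, for a total of $O(n\tau^{\omega-1}\log^2n)$. The rest of the phase will cost $\tilde O(n\tau)$.

**Step 2: represent $z$.** Put $q(t)=\int_0^t(p-v)$ and $r(t)=\int_0^ta$. Then $z=q-r-2Pq$.

A *counter at $\nu$* is a function $f^Tq(t)+f'^Tr(t)$, where $f,f'$ are fixed vectors supported on $\nu$. It is piecewise linear, and its slope changes only when a coordinate in $\nu$ is refreshed. We store all its breakpoints, so it can be evaluated at any past time by binary search. We will keep $\tilde O(\tau)$ counters per node, so a refresh costs $\tilde O(\tau)$.

Keep the entries of $V_\nu^Tq$ as counters at $\nu$. For a vector $g$ supported on $\nu$,
$$g^Tz=\Big[g^T(q-r)-2\Big(\sum_{\nu'\subseteq\nu}V_{\nu'}U_{\nu'}^Tg\Big)^Tq\Big]-2\sum_{\nu'\supsetneq\nu}(g^TU_{\nu'})(V_{\nu'}^Tq).$$
The bracket is one more counter at $\nu$. Its coefficients and the vectors $g^TU_{\nu'}$ take $\tilde O(|\nu|\tau)$ operations to precompute. Afterwards, $g^Tz$ can be evaluated at any past time in $\tilde O(\tau)$ operations.

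Do this for $g=e_i$ at each leaf $i$. At each internal node $\nu$, do it for the $O(\log n)$ rows of a normalized random sign matrix $\Pi_\nu$. The total preprocessing cost is $\tilde O(n\tau)$. By the Johnson–Lindenstrauss lemma [21], each fixed $w\in\mathbb R^\nu$ satisfies
$$\tfrac12\|w\|\le\|\Pi_\nu w\|\le2\|w\| \tag{9}$$
except with probability $n^{-\beta}$, where the constant $\beta$ is as large as we wish.

**Step 3: choose the refresh rule.** Let $\eta=1/(4(L+1))$. For a dyadic interval $I$ of steps, let $\Delta_Iz$ be the change of $z$ over $I$. When $I$ ends, refresh every $i$ with $|\Delta_Iz_i|\ge\eta$. Timer refreshes are scheduled in a priority queue.

The time since the last refresh of $i$ is a disjoint union of at most $2(L+1)$ dyadic intervals. None of them triggered a refresh of $i$, so $|z_i-\hat z_i|\le1/2$. The rule is therefore admissible.

The dyadic intervals of any one length partition $[0,T]$. Writing $|I|$ for duration, Cauchy–Schwarz and (4) give
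$$\sum_I\|\Delta_Iz\|^2\le\sum_I|I|\int_I\|u-a\|^2\le2T\cdot4nW=\tilde O(n). \tag{10}$$
So there are $\tilde O(n)$ refreshes.

**Step 4: find the coordinates to refresh.** When $I$ ends, search the tree from the root. Visit the children of $\nu$ if $\|\Pi_\nu(\Delta_Iz)_\nu\|\ge\eta/2$, and test each visited leaf exactly. If (9) holds for all the vectors $(\Delta_Iz)_\nu$, the search finds exactly the required coordinates. It then visits $O(1+\eta^{-2}\|\Delta_Iz\|^2\log n)$ nodes. By (10), all searches together cost $\tilde O(n\tau)$.

The trajectory defined by Step 3 is deterministic, so its vectors $(\Delta_Iz)_\nu$ do not depend on the sketches. A union bound gives (9) for all of them with high probability. On that event, induction over the steps shows that the implementation follows this trajectory.

Finally, compute the output from $\bar p=v+q(T)/(W+T)$, and check its gap and its membership in $\mathcal N$. If the check fails or the time bound is exceeded, restart with new sketches. ∎

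## 5. A phase with the optimal number of back-solves

We now prove Theorem 2. Most coordinates are updated together, using back-solves. A few are updated at faster rates, using a small stored submatrix of $C$.

Set
$$\kappa=\sqrt{n/\sigma},\qquad R=\sqrt{\sigma n},\qquad W=4R,\qquad T=W/\theta=8\kappa,$$
$$R_\ell=2^{-\ell}R,\qquad h_\ell=16^{-\ell}\qquad(\ell=0,1,2,\dots).$$
Each coordinate has a *level* $\ell_i$, initially $0$. Let $H_\ell=\{i:\ell_i\ge\ell\}$. For vectors on any set of coordinates, the *box* is given by $|z_i|\le R_{\ell_i}$, and the *energy* is
$$\mathcal E(z)=\sum_i z_i^2/h_{\ell_i}.$$

### 5.1 Moves

The levels are fixed in this subsection. For $H\subseteq\{1,\dots,n\}$ and an offset $g\in\mathbb R^H$, define on $\mathbb R^H$
$$u(p)=g+C_{HH}\,p,\qquad \Gamma(p)=\|p\|^2-\|u(p)\|^2-|H|\theta .$$
The function $\Gamma$ is convex, since $\|C_{HH}\|\le1$.

A **move** from $z\in\mathbb R^H$ is a triple $(\lambda,p,a)$ with $\lambda>0$ and $p\ge\varphi(a)$ whose endpoint $z'=z+\lambda(u(p)-a)$ satisfies
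$$\mathcal E(z')+\lambda\Gamma(p)\le\mathcal E(z). \tag{11}$$
Two operations produce new moves.

- *Shortening.* Decreasing $\lambda$ to any positive value gives a move, because $\mathcal E$ is convex.
- *Merging.* Given consecutive moves, add their lengths $\lambda$ and take the $\lambda$-weighted means of $p$ and $a$. This gives a move with the same final endpoint, because $u$ is affine and $\varphi,\Gamma$ are convex.

The procedure $\mathrm{Move}(\ell,g,z)$ works on $H=H_\ell$, with $z$ in the interior of the box. Write $J=H_{\ell+1}$ and $I=H_\ell\setminus J$.

1. Set $a_I=z_I/h_\ell$ and $p_I=\varphi(a_I)$.
2. If $J=\emptyset$, set $\lambda=h_\ell$. Otherwise, starting from $z_J$, make up to 16 consecutive calls to $\mathrm{Move}(\ell+1,\ g_J+C_{JI}p_I,\ \cdot\,)$. Stop as soon as an endpoint lies on the boundary of the box. Merge the results into $(\lambda,p_J,a_J)$.
3. Compute $u=g+C_{HH}p$. If $z+\lambda(u-a)$ is outside the box, decrease $\lambda$ until this point is on the boundary. Return $(\lambda,p,a)$.

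**Lemma 8.** The procedure returns a move with $\lambda\le h_\ell$ whose endpoint lies in the box. Either $\lambda=h_\ell$, or the endpoint lies on the boundary.

*Proof.* We use downward induction on $\ell$. After Step 2, $\lambda\le16h_{\ell+1}=h_\ell$. Consider the triple before any shortening in Step 3.

The offset passed to the recursive calls makes their merged vector $u$ equal to $u_J$. So the terms of (11) indexed by $J$ satisfy that inequality, by induction and merging.

For $i\in I$ we have $z_i'=(h_\ell-\lambda)a_i+\lambda u_i$. By convexity of the square and the identity $a_i^2=p_i^2-\theta$,
$$\frac{(z_i')^2}{h_\ell}\le(h_\ell-\lambda)a_i^2+\lambda u_i^2=\frac{z_i^2}{h_\ell}-\lambda(p_i^2-u_i^2-\theta).$$
Adding these inequalities proves (11), and shortening preserves it.

If Step 3 shortens the move, the endpoint is on the boundary. If it does not, and $\lambda<h_\ell$, then by induction the last recursive call ended on the boundary. So does the returned move. ∎

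### 5.2 Proof of Theorem 2

Start with $z=0$ and $t=0$. While $t<T$, do the following.

1. Call $\mathrm{Move}(0,-Cv,z)$. Append the result to the run and replace $z$ by its endpoint.
2. *Promote* every $i$ with $|z_i|=R_{\ell_i}$: set $z_i=0$ and increase $\ell_i$ by one. When $i$ first enters $H_1$, compute and store the column $Ce_i$.

**Correctness.** The entry $Z_i$ is the sum of the current $z_i$ and the values discarded at the promotions of $i$. Therefore
$$|Z_i|\le\sum_{\ell\ge0}R_\ell=2R=W/2.$$
At level $0$ we have $\Gamma(p)=G(p)-n\theta$. A promotion from level $\ell$ discards energy $R_\ell^2/h_\ell=4^\ell R^2$. Summing (11) over the run gives
$$E\ge\mathcal E(z)+R^2K\ge0,\qquad\text{where } K=\sum_{\ell\ge0}4^\ell|H_{\ell+1}|.$$
Since $t<T+1$ at all times, Lemma 5(a) implies
$$K\le\frac{n(2W+\theta)}{R^2}=8\kappa+\tfrac12. \tag{12}$$

The number of promotions is at most $K$. Every iteration has length $1$ or causes a promotion, so there are at most $T+1+K\le16\kappa+\frac32$ iterations. At termination, Lemma 5(b) shows that the output completes the phase.

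**Back-solves.** A call at level $0$ uses at most two products with $C$. One computes $C(p_I-v)$, with $p_I$ padded by zeros, and the other computes $C(p-v)$. Deeper calls use only stored entries of $C_{H_1H_1}$. Counting the stored columns and one product for the output, the total is at most
$$2\big(16\kappa+\tfrac32\big)+\big(8\kappa+\tfrac12\big)+1\le45\kappa.$$

**Other operations.** One iteration makes at most $16^\ell$ calls at level $\ell\ge1$. Each costs $O(|H_\ell|^2)$, apart from its recursive calls. We have
$$\sum_{\ell\ge1}16^\ell|H_\ell|^2=16\sum_{\ell\ge0}\big(4^\ell|H_{\ell+1}|\big)^2\le16K^2 .$$
By (12), an iteration costs $O(n+\kappa^2)=O(\kappa^2)$. The phase therefore costs $O(\kappa^3)$. ∎

## 6. The lower bound

We prove Theorem 3. Put
$$k=\Big\lfloor\tfrac1{160}\sqrt{n/\sigma}\Big\rfloor,\qquad m=\lfloor\sigma n/2\rfloor+1,\qquad n_0=n/2-m.$$
We may assume $k\ge3$, since otherwise the theorem is vacuous. From $m\le3\sigma n/2$ and $n_0\ge n/8$ we obtain
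$$2m>\sigma n,\qquad 16k\sqrt m\le n_0. \tag{13}$$

**The instance.** Partition the coordinates into blocks $F,F'$ of size $m$ and $Y,Y'$ of size $n_0$. Choose $k$ disjoint pairs $(i^+,i^-)$ in $Y$. Let $J:\mathbb R^k\to\mathbb R^Y$ send $e_i$ to $(e_{i^+}-e_{i^-})/\sqrt2$, and define $J'$ in the same way for $Y'$.

For $\alpha=(\alpha_0,\alpha')$ and $\beta=(\beta_0,\beta')$ in $\mathbb R^{1+k}$, define the isometry
$$\iota(\alpha,\beta)=\frac{\alpha_0\mathbf1_F+\beta_0\mathbf1_{F'}}{\sqrt m}+\frac{J(\alpha'-\beta')+J'(\alpha'+\beta')}{\sqrt2}.$$
Let $L_0$ be spanned by $\mathbf1_Y$ and the vectors of $\mathbb R^{Y'}$ orthogonal to both $\mathbf1_{Y'}$ and the range of $J'$. Define $L_1$ by exchanging the roles of $(Y,J)$ and $(Y',J')$. Then $\mathbb R^n$ is the orthogonal sum of $L_0$, $L_1$ and the range of $\iota$.

Let $U$ be a Haar-random orthogonal matrix of order $k+1$. The rows of $A$ are a fixed orthonormal basis of $L_1$ and the vectors $\iota(e_j,-Ue_j)/\sqrt2$. Then $AA^T=I$, and
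$$\ker A=L_0\oplus\{\iota(\alpha,U\alpha)\},\qquad \operatorname{range}A^T=L_1\oplus\{\iota(\alpha,-U\alpha)\}.$$
A product with $A$ or $A^T$ can be simulated by one product with $U^T$ or $U$.

**The gap of a feasible pair.** Every feasible pair has the form
$$x\in\mathbf1+L_0+\iota(\alpha,\beta),\qquad s\in\mathbf1+L_1+\iota(\tilde\alpha,-\tilde\beta),$$
with $\beta=U\alpha$ and $\tilde\beta=U\tilde\alpha$. Let $\xi\ge0$ be the mean of $x$ on $Y$, and let $\tilde\xi\ge0$ be the mean of $s$ on $Y'$.

The entries of $x$ at $i^\pm$ are $\xi\pm(\alpha'-\beta')_i/2$, and the analogous formula holds for $s$ on $Y'$. Nonnegativity gives
$$\|\alpha'-\beta'\|\le2\xi\sqrt k,\qquad\|\tilde\alpha'-\tilde\beta'\|\le2\tilde\xi\sqrt k. \tag{14}$$
Since $x-\mathbf1$ is orthogonal to $s-\mathbf1$,
$$x^Ts=2m+n_0(\xi+\tilde\xi)+\sqrt m\,(\alpha_0+\beta_0+\tilde\alpha_0-\tilde\beta_0). \tag{15}$$

**A constraint that depends on $\det U$.** Let $\epsilon=(-1)^k\det U$. The orthogonal matrix $\operatorname{diag}(\epsilon,I)\,U$ has order $k+1$ and determinant $(-1)^k$, so it has eigenvalue $1$. It is uniformly distributed among the orthogonal matrices of that determinant, so its law is invariant under conjugation.

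A uniformly chosen unit fixed vector $(w_0,w')$ of this matrix is therefore uniform on the sphere. The density of $w_0$ is at most $\sqrt{(k+1)/(2\pi)}$, so $|w_0|\ge1/(8\sqrt k)$ with probability at least $3/4$.

We have $U(w_0,w')=(\epsilon w_0,w')$. Whenever $\beta=U\alpha$, preservation of inner products gives $w_0(\alpha_0-\epsilon\beta_0)=w'^T(\beta'-\alpha')$. Hence, with probability at least $3/4$,
$$|\alpha_0-\epsilon\beta_0|\le8\sqrt k\,\|\alpha'-\beta'\|\quad\text{for all }\alpha,\text{ with }\beta=U\alpha. \tag{16}$$

**The algorithm cannot learn $\epsilon$.** Fix the algorithm's random choices. Add one query to compute $b$. Add two final queries $U\alpha$ and $U\tilde\alpha$, where $\alpha$ and $\tilde\alpha$ are the first components of $\iota^T(x-\mathbf1)$ and $\iota^T(s-\mathbf1)$ for the output $(x,s)$.

There are at most $k$ queries in total, so they determine $U$ on a proper subspace $\mathcal V\subset\mathbb R^{k+1}$. By invariance of Haar measure and induction over the queries, $U$ is conditionally uniform among the orthogonal matrices with this restriction to $\mathcal V$.

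Choose a unit vector $r\perp\mathcal V$ as a function of the transcript, and put $U^*=U(I-2rr^T)$. Then $U^*$ is also Haar distributed. It agrees with $U$ on $\alpha$ and $\tilde\alpha$, and it has the opposite determinant.

With probability at least $1/2$, (16) holds for both $U$ and $U^*$. If the output is feasible, it then satisfies (16) with both signs. Combining this with (14),
$$|\alpha_0|+|\beta_0|\le16k\xi,\qquad|\tilde\alpha_0|+|\tilde\beta_0|\le16k\tilde\xi.$$
Now (15) and (13) give
$$x^Ts\ge2m+(n_0-16k\sqrt m)(\xi+\tilde\xi)>\sigma n.\qquad∎$$

## 7. Proof of Theorem 4

**Initialization.** Delete any zero rows, and rescale so that $\rho=1$, $\|c\|_\infty\le1$ and $\|A\|_1+\|b\|_1\le1$. With $M=3/\delta$, consider
$$\min\ c^Tx+M\mathbf1^T(y^++y^-)\quad\text{s.t.}\quad Ax+y^+-y^-=b,\quad \mathbf1^Tx+w=1,\quad x,y^\pm,w\ge0.$$
This program has full row rank, $d+1$ rows, $O(n)$ columns and $O(N)$ nonzeros.

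Start from $x_i=w=1/(n+1)$ and $y^\pm=\mathbf1\pm(b-Ax)/2$. Take dual multiplier $-(n+1)M$ for the last row and $0$ for the other rows. All complementarity products lie in $[M/2,3M/2]$. So this point lies in $\mathcal N$ and has gap $O(n/\delta)$.

After $O(1+\log(n/\delta)/\log(1/\sigma))$ phases, the gap is at most $\delta$. The auxiliary optimum is at most $\mathrm{OPT}$, so
$$c^Tx+M\|Ax-b\|_1\le\mathrm{OPT}+\delta.$$
Since $\mathrm{OPT}\le1$ and $c^Tx\ge-1$, it follows that $\|Ax-b\|_1\le3/M=\delta$. Thus $x$ is a $\delta$-solution.

**Part (a).** Apply Theorem 1 with $\sigma=1/2$. For the second bound, take $\sigma=\min\{1/2,\,n^{-(\omega-2)/2}\}$, so that each phase costs $O(n^\omega)$.

**Part (b).** Extend the dissection to the auxiliary program. Attach $y_j^\pm$ to a column in the support of row $j$. Replace each leaf by a balanced tree on that column and its attached variables. Add a new root whose children are the old root and $w$. The width is still at most $\tau$, and the depth is still $O(\log n)$. Now apply Proposition 7.

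**Part (c).** A back-solve reduces to $O(N)$ operations and one system in the positive definite matrix $B=AXS^{-1}A^T$. A product with $B$ costs $O(N)$.

Let $q=\min\{d,\lceil\sqrt n\rceil\}$ and $m=\lceil d/q\rceil$, and pad $B$ with an identity block to order $mq$. We use two results of Eberly, Giesbrecht, Giorgi, Storjohann and Villard [22, Theorem 2.1, Sections 3–4 and Appendix].

1. Let $J=(I_q,\dots,I_q)^T$. Let $\Lambda$ be diagonal, with $m$ independent random entries from a sufficiently large polynomial-size set of positive integers, each repeated $q$ times consecutively. Put $\tilde B=\Lambda B\Lambda$. If the leading principal minors of $B$ are nonzero, then $K=[J,\tilde BJ,\dots,\tilde B^{m-1}J]$ is nonsingular with probability at least $1/2$. In that case $H=K^T\tilde BK$ is a nonsingular block Hankel matrix, and
$$B^{-1}=\Lambda KH^{-1}K^T\Lambda.$$
2. For such a block Hankel matrix, with $m\times m$ blocks of order $q$, one can express $H^{-1}$ as a difference of two products of block triangular Hankel and Toeplitz matrices in $\tilde O(mq^3)$ operations.

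The blocks $J^T\tilde B^jJ$ of $H$ require $O(mq)$ products with $B$. So preprocessing costs $\tilde O(dN+dq^2)=\tilde O(dN)$.

Afterwards, applying $K$ or $K^T$ to a vector takes $O(m)$ products with $B$. Applying $H^{-1}$ takes $\tilde O(mq^2)$ operations by fast convolution. A back-solve therefore costs
$$\tilde O(mN+mq^2)=\tilde O\big((1+d/\sqrt n)N\big).$$

By Theorem 2, a $\frac12$-phase needs this preprocessing once, together with $O(\sqrt n)$ back-solves and $O(n^{3/2})$ other operations. The total is $\tilde O((d+\sqrt n)N)$. If preprocessing fails or a solve has a nonzero residual, restart the phase with a new $\Lambda$. The expected number of attempts is constant. ∎
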